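\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}

\title{Almost everywhere regularity of the free boundary in the two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove a partial regularity theorem for the two-phase Stefan problem, in any dimension and for all positive times. For every initial temperature of class $C^{1,1}$ and almost every value of the melting temperature, the weak solution is classical outside a closed subset of the free boundary which has zero surface measure at almost every time. No smallness, monotonicity or non-degeneracy of the data is assumed.
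\end{abstract}

\section{Introduction.}
Let $\Omega\subset\R^n$, $n\geqslant2$, be a bounded smooth domain and $Q=\Omega\times]0,\infty[$. The subject of this paper is the two-phase Stefan problem
\begin{gather}
\partial_t\big(\beta(u)+\chi\big)=\Delta u,\qquad \one_{\{u>0\}}\leqslant\chi\leqslant\one_{\{u\geqslant0\}}\quad\text{in } Q,\label{eq}\\
u=\varphi-\theta\ \text{ on }\partial'Q,\qquad \chi=\one_{\{\varphi>\theta\}}\ \text{ for }t=0.\label{data}
\end{gather}
Here $\beta(u)=c^+u_+-c^-u_-$ with constants $c^\pm>0$, the function $\chi$ is the liquid fraction, and $\theta\in\R$ is the melting temperature. The initial temperature $\varphi=\varphi(x)$ satisfies
\begin{equation}\label{phi}
\varphi\in C^{1,1}(\overline\Omega).
\end{equation}
By a solution of (\ref{eq}) in an open set we mean a pair $(u,\chi)$, with $u$ continuous and $Du\in L^2_{loc}$, which satisfies the equation in distributions. Conditions imposed on $\chi$ are meant almost everywhere.

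The \emph{free boundary} $\Gamma$ consists of the points having no neighbourhood in which $\chi\equiv0$ or $\chi\equiv1$. A point of $\Gamma$ is \emph{regular} if, in a neighbourhood of it and after a rotation of $\R^n$,
\begin{itemize}
\item $\chi=\one_{\{x_n>f(x',t)\}}$, where $f$ is of class $C^{1,1/4}$ jointly in $(x',t)$;
\item $Du_+$ and $Du_-$ are H\"older continuous up to $\Gamma$ from the respective sides;
\item the Stefan condition holds at every point of $\Gamma$:
\begin{equation}\label{stefan}
\partial_tf=\big(|Du_-|-|Du_+|\big)\sqrt{1+|Df|^2}.
\end{equation}
\end{itemize}
The remaining points of $\Gamma$ form the \emph{singular set} $\Sigma$, which is relatively closed. We write $\Gamma(t)$ and $\Sigma(t)$ for the time slices.

\subsection{Background and main result.}
There are two basic ways to insert a jump into the heat equation. If it is placed in the source term, one gets the two-phase obstacle problem $\Delta u-\partial_tu=\lambda^+\one_{\{u>0\}}-\lambda^-\one_{\{u<0\}}$. For that problem Shahgholian, Uraltseva and Weiss \cite{SUW09} described the free boundary where the two phases meet, and Apushkinskaya and Uraltseva \cite{AU12} bounded $\partial_tu$ and $D^2u$ up to the initial state under the assumption (\ref{phi}). If the jump is placed under the time derivative, one gets (\ref{eq}), about which much less is known.

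Weak solutions of (\ref{eq}) exist for all times \cite{Ka61,Ol60} and are continuous \cite{CE83,DB82}, but their gradients can be unbounded \cite{HV97}. Smooth non-degenerate data give classical solutions for a short time \cite{Me92}. In the one-phase case integration in time leads to an obstacle problem, and the singular set is well understood \cite{Ca77,FRS24}. This reduction is not available for two phases.

The closest results are due to Athanasopoulos, Caffarelli and Salsa \cite{ACS96b,ACS98}. They proved that Lipschitz free boundaries, and suitably flat ones, are $C^1$, provided that a non-degeneracy condition holds along the whole free boundary. Without this condition a corner may persist. Choi and Kim \cite{CK12} treated initial interfaces with small Lipschitz constant. De Silva, Forcillo and Savin \cite{DFS21} gave a perturbative proof of a flatness theorem for one phase, and the linear transmission problem needed to carry that proof over to two phases was recently studied by Ferrari, Giovagnoli and Jesus \cite{FGJ26}. All these results on the two-phase free boundary start from an assumption on its shape. To our knowledge, it was not known that a solution with general data has any regular point after the first singularities have formed.

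Our main result is the following.

\begin{theorem}\label{main}
Let $\varphi$ satisfy (\ref{phi}). Then for almost every $\theta\in\R$ the solution of (\ref{eq})--(\ref{data}) has these properties.
\begin{itemize}
\item[(i)] $\Gamma=\{u=0\}\cap Q$, and $\cH^n(\Gamma\cap\{t<T\})<\infty$ for every $T$.
\item[(ii)] $\cH^{n-1}(\Sigma(t))=0$ for almost every $t>0$.
\item[(iii)] The regular points form an open dense subset of $\Gamma$.
\end{itemize}
\end{theorem}

Two local theorems, valid for arbitrary solutions, lead to it. In the first one, non-degeneracy is required at a single scale and of one phase only.

\begin{theorem}\label{flat}
For every $K\geqslant1$ there is $\e_0=\e_0(n,c^\pm,K)>0$ with the following property. Let $0<r\leqslant\e_0$, $|\nu|=1$, $|V|\leqslant K$, and $y=x\cdot\nu-Vt$. Let $(u,\chi)$ solve (\ref{eq}) in $\{|x-Vt\nu|<r,\ |t|<r\}$, with $0\in\Gamma$ and
$$
|u|\leqslant Kr,\qquad u\geqslant\frac{y-\e_0r}{K}\ \text{ where }y>\e_0r,\qquad \chi=0\ \text{ where }y<-\e_0r .
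$$
Then all points of $\Gamma$ with $|x|,|t|<\e_0r$ are regular.
\end{theorem}

We call $z\in\Gamma$ a \emph{cone point} if there is an open circular cone $\mathcal K\subset\R^{n+1}$, with vertex $0$ and with axis in $\R^n\times\{0\}$, such that near $z$ we have $u>0$ in $z+\mathcal K$ and $\chi=0$ in $z-\mathcal K$.

\begin{theorem}\label{cone}
For every solution of (\ref{eq}), $\cH^n$-almost every cone point is regular.
\end{theorem}

\begin{remark}
In particular, a Lipschitz free boundary $x_n=f(x',t)$ separating $\{u>0\}$ from $\{\chi=0\}$ is regular outside a closed $\cH^n$-null set, with no non-degeneracy assumption. Higher regularity of classical solutions is studied in \cite{Ko98}; we do not pursue it.
\end{remark}

\begin{remark}
Theorem~\ref{main} gives no information about the exceptional values of $\theta$. We also do not claim that $\cH^n(\Sigma)=0$, since points where the front moves with infinite speed are not excluded.
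\end{remark}

The proof is organized as follows. In \cite{AU12} the bound on $\Delta\varphi$ is propagated from the initial state to a bound on $\partial_tu$. For (\ref{eq}) this idea still bounds the derivatives of $u$ \emph{relative to the derivative in $\theta$}. We deduce in \S2 that the free boundaries for different $\theta$ are level sets of one Lipschitz function. Almost every level set of a monotone family was studied, for other problems, in \cite{ES95,FRS20}. Theorem~\ref{flat} is proved in \S\S3--4. The scheme (a Harnack inequality, linearization, profiles with time-dependent slopes) is that of \cite{DFS21}. Unlike there, we linearize in the weak formulation, and only the sum of the two slopes is bounded from below. In \S5 we verify the hypotheses of Theorem~\ref{flat} almost everywhere, by means of the sawtooth domains familiar from the theory of harmonic measure.

\subsection{Notation.}
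Points of $\R^{n+1}$ are written $z=(x,t)=(x',x_n,t)$, and $|z|$ is the Euclidean norm. Further,

\noindent $v_\pm=\max\{\pm v,0\}$, and $\one_E$ is the indicator of $E$;

\noindent $D$ and $\Delta$ act in the space variables, and a dot means $d/dt$;

\noindent $\delta(\cdot)$ is the Dirac measure, and $\cH^k$ is the Euclidean Hausdorff measure;

\noindent $\partial'$ denotes the parabolic boundary;

\noindent $\cC_\ell=B_\ell\times]-\ell,\ell[$ and $\cC_\ell(z)=z+\cC_\ell$.

The letter $N$, with or without indices, stands for positive constants. They may always depend on $n$ and $c^\pm$.

We also consider, for $r>0$, the equation
\begin{equation}\tag{$E_r$}
\partial_t\big(r\beta(u)+\chi\big)=\Delta u,\qquad \one_{\{u>0\}}\leqslant\chi\leqslant\one_{\{u\geqslant0\}}.
\end{equation}
If $(u,\chi)$ solves $(E_r)$, then $u_{z,\ell}=\ell^{-1}u(z+\ell\,\cdot)$ and $\chi(z+\ell\,\cdot)$ solve $(E_{r\ell})$. Sub- and supersolutions are defined by replacing $=$ with $\leqslant$ and $\geqslant$. For a solution, $\chi$ is weakly continuous in $t$, so it has a trace on every time slice.

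\subsection{Useful facts}
We collect the known results used below.

\begin{fact}\label{comp}
Problem (\ref{eq})--(\ref{data}) has a unique weak solution, and $u$ is continuous in $Q$. Let $(u_1,\chi_1)$ be a subsolution and $(u_2,\chi_2)$ a supersolution of $(E_r)$ in a bounded cylinder with smooth base, with $u_i$ bounded and $Du_i\in L^2$. If $u_1\leqslant u_2$ on the parabolic boundary and $\chi_1\leqslant\chi_2$ on the bottom, then both inequalities hold in the cylinder.
\end{fact}

\begin{proof}
See \cite{Fr68,Me92} for existence and comparison, and \cite{CE83,DB82} for continuity.
\end{proof}

\begin{fact}\label{sub}
A solution of $(E_r)$ satisfies $(\Delta-rc^\pm\partial_t)u_\pm\geqslant0$. If $B$ is a ball, $u\geqslant0$ in $B\times[t_1,t_2]$ and $u(x,t_1)>0$ for some $x\in B$, then $u(x,t_2)>0$. The same holds for $-u$.
\end{fact}

\begin{proof}
The function $u_\pm$ is continuous and solves the corresponding heat equation where it is positive. This gives the first claim. If $u\geqslant0$, then $\partial_t\chi=(\Delta-rc^+\partial_t)u_+\geqslant0$. Hence $\chi=1$ in $B'\times]t_1,t_2[$ for a small ball $B'\ni x$, and the strong maximum principle applies there.
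\end{proof}

\begin{fact}\label{lip}
Let $f(x',t)$ be Lipschitz in all variables, and let $c>0$. Let $h$ be continuous near a point of the graph $x_n=f$, zero below the graph, and a positive solution of $\Delta h=c\,\partial_th$ above it. Then, in a smaller neighbourhood of this point:
\begin{itemize}
\item[(a)] $h$ is non-decreasing along an open cone of directions in $\R^{n+1}$ which contains $e_n$;
\item[(b)] $\Delta h-c\,\partial_th=k(x',t)\,\delta(x_n-f)$, where $k\in L^1$ and $k>0$ a.e.
\end{itemize}
\end{fact}

\begin{proof}
For (a) see \cite{ACS96a} or \cite[Ch.~13]{CS05}. In (b) we may assume that $f$ has compact support. If $h$ is the Green function, the measure in question is the adjoint caloric measure. By \cite{LM95}, this measure and surface measure are mutually absolutely continuous. Any other $h$ is locally comparable to the Green function by the boundary comparison principle \cite[Ch.~13]{CS05}. If $h_1\leqslant Nh_2$, then $Nh_2-h_1$ is subcaloric, so the measures are comparable as well.
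\end{proof}

\section{Estimate of the level set function}
In this section $u^\theta$ denotes the solution of (\ref{eq})--(\ref{data}), and $N$ may depend on $\Omega$ and $\varphi$.

\begin{lemma}\label{shift}
If $z,\bar z\in Q$ and $\bar\theta>\theta+N|z-\bar z|$, then $u^{\bar\theta}(\bar z)\leqslant u^\theta(z)$.
\end{lemma}

\begin{proof}
Let $\Delta\psi=-1$ in $\Omega$ and $\psi=0$ on $\partial\Omega$. By (\ref{phi}), for large $N$ the functions $\varphi-\theta+Nt$ and $\varphi-\theta+N\psi$, paired with the indicators of their positivity sets, are supersolutions. With $-N$ in place of $N$ they are subsolutions. Fact~\ref{comp} gives
\begin{equation}\label{bar}
|u^\theta-(\varphi-\theta)|\leqslant N\min\{t,\operatorname{dist}(x,\partial\Omega)\}.
\end{equation}
Put $\zeta=\bar z-z$ and compare $u^{\bar\theta}(\cdot+\zeta)$ with $u^\theta$ in the cylinder $Q\cap(Q-\zeta)$. On its parabolic boundary both arguments lie within distance $|\zeta|$ of $\partial'Q$. By (\ref{bar}), the difference of the two functions is at most $N|\zeta|+\theta-\bar\theta<0$ there, and it stays negative nearby. A strict inequality between temperatures also orders the liquid fractions. It remains to apply Fact~\ref{comp} in a slightly smaller cylinder with smooth base.
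\end{proof}

\begin{lemma}\label{level}
There is a Lipschitz function $\Theta$ on $\overline Q$ such that, for every $\theta$,
$$
u^\theta>0\ \text{ in }\{\Theta>\theta\},\qquad u^\theta<0\ \text{ in }\{\Theta<\theta\}.
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{shift}, $u^\theta$ is non-increasing in $\theta$. Set
$$
\Theta_1(z)=\sup\{\theta:u^\theta(z)>0\},\qquad\Theta_2(z)=\inf\{\theta:u^\theta(z)<0\}.
$$
Then $\Theta_1\leqslant\Theta_2$. By (\ref{bar}) and Lemma~\ref{shift}, both functions are finite, Lipschitz, and equal to $\varphi$ at $t=0$. We have to show that they coincide.

Near a point where $\Theta_1<\Theta_2$, choose a cylinder $U$ with $\sup_U\Theta_1<\inf_U\Theta_2$. Let $(x,t_1)\in U$ and $\theta<\Theta_1(x,t_1)$. Then $u^\theta\geqslant0$ in $U$ and $u^\theta(x,t_1)>0$. By Fact~\ref{sub}, $u^\theta(x,t)>0$ at all later points $(x,t)\in U$. Thus $\Theta_1$ is non-decreasing in $t$ in $U$. In the same way $\Theta_2$ is non-increasing. So $\Theta_2-\Theta_1$ is locally non-increasing in $t$ wherever it is positive. Since it vanishes at $t=0$, it vanishes identically.
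\end{proof}

\section{Estimates near a flat free boundary}
The first lemma concerns one phase and involves no free boundary condition. Let $\omega$ be the bounded harmonic function in $\{|x'|<\frac14,\ 0<x_n<\frac14\}$ which equals $1$ on the face $x_n=0$ and $0$ on the other faces. By Hopf's lemma, $c_0:=-2D_n\omega(0)>0$.

\begin{lemma}\label{bulk}
Let $M\geqslant1$, $0<R\leqslant\frac1{32}$, $0\leqslant\sigma\leqslant1$, $0<r\leqslant\e$, and $L=\Delta-rc\,\partial_t$ with $c\in\{c^+,c^-\}$. Let $f(x',t)$ and $a(t)$ satisfy
$$
|Df|+|D^2f|\leqslant M\e,\qquad|\partial_tf|\leqslant M,\qquad0\leqslant a\leqslant1,\qquad r|\dot a|\leqslant\e .
$$
Put $Y=x_n-f$ and $\Pi=\{|x'|,|Y|,|t|<\frac14\}$. Let $w\in C(\overline\Pi)$ be a non-negative function with $Lw\geqslant0$ and
$$
Lw=0\ \text{ for }Y>\sigma\e,\qquad w=0\ \text{ for }Y<-\sigma\e,\qquad|w-aY_+|\leqslant M\e .
$$
If $\e\leqslant\e(n,c,M,R)$, then there is a Lipschitz function $\tilde a(t)\geqslant0$ such that
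\begin{gather}
|\tilde a-a|\leqslant N\e,\qquad rR^2|\dot{\tilde a}|\leqslant NR^{3/4}\e,\label{slope}\\
\big(\tilde a+\e(c_0\sigma a-NR^{3/4})\big)(Y-\sigma\e)_+\leqslant w\leqslant\tilde a\,(Y+\sigma\e)_+\label{trap}
\end{gather}
for $|x'|,|Y|\leqslant R$ and $|t|\leqslant\frac18$. The constant $N=N(M)$ does not depend on $R$.
\end{lemma}

\begin{proof}
Let $w_1$ solve $Lw_1=0$ in $\Pi\cap\{Y>-\sigma\e\}$ with boundary values $w$. Let $w_2$ be the bounded solution of $Lw_2=0$ in $\Pi\cap\{Y>\sigma\e\}$ which vanishes on the face $Y=\sigma\e$ and equals $w$ on the rest of the parabolic boundary. Then $w\leqslant w_1$ and $w_2\leqslant w$ in the respective domains. Write
$$
w_1=a(Y+\sigma\e)+\e k_1,\qquad w_2=a(Y-\sigma\e)+\e k_2 .
$$
Each $k_i$ vanishes on the lower face of its domain, is bounded by $N$ on the parabolic boundary, and satisfies $|Lk_i|\leqslant N$. Comparison with $N(2-Y^2)$ gives $|k_i|\leqslant N$.

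In the variables $x'$, $Y$, $\tau=t/(rc)$, the coefficients of $L$ differ from those of $\Delta-\partial_\tau$ by at most $N\e$. We apply the boundary $W^{2,1}_p$ estimate with $p=4(n+2)$. It shows that, for $|x'|,|Y|\leqslant\frac18$ and $|t|\leqslant\frac3{16}$, the gradients $Dk_i$ are bounded by $N$ in the parabolic H\"older norm of exponent $3/4$ in these variables. Let $p_i(t)$ be the value of $\partial_Yk_i$ at the centre of the lower face. For $|x'|,|Y|\leqslant R$ we obtain, in the respective domains,
$$
|k_1-p_1(Y+\sigma\e)|\leqslant NR^{3/4}(Y+\sigma\e),\qquad|k_2-p_2(Y-\sigma\e)|\leqslant NR^{3/4}(Y-\sigma\e).
$$
Let $\bar p(t)$ be the mean of $p_1$ over $[t-rR^2,t]$. Then $|\bar p-p_1|+rR^2|\dot{\bar p}|\leqslant NR^{3/4}$. With a suitable $N$, the function $\tilde a=a+\e(\bar p+NR^{3/4})$ satisfies (\ref{slope}) and the upper bound in (\ref{trap}). In particular $\tilde a\geqslant0$.

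The lower bound follows once we know that
\begin{equation}\label{gain}
\sup_{|t|\leqslant1/8}|p_2-p_1-c_0\sigma a|\to0\quad\text{as }\e\to0,
\end{equation}
uniformly in the data. Take any sequence of data with $\e\to0$ and any times $|t_j|\leqslant\frac18$. Shift $\tau$ so that $t_j$ corresponds to $\tau=0$. We may assume that $\sigma a(t_j)\to s$. Since $|da/d\tau|\leqslant c\e$, we have $\sigma a\to s$ locally uniformly in $\tau$. The functions
$$
v=(w_1-w_2)/\e=2\sigma a+k_1-k_2
$$
are bounded and solve $Lv=0$ for $Y>\sigma\e$. They vanish on the side and upper faces. On the face $Y=\sigma\e$ they tend to $2s$, locally uniformly in $|x'|<\frac14$, by the boundary estimate for $k_1$. A subsequence therefore converges to a bounded caloric function in $\{|x'|<\frac14,\ 0<Y<\frac14\}\times\R$ with the boundary values of $2s\omega$. By uniqueness it equals $2s\omega$. The H\"older bounds for $Dk_i$ give convergence of $\partial_Yv$ at the centre of the face. Hence $(p_1-p_2)(t_j)\to-c_0s$, which proves (\ref{gain}).
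\end{proof}

Fix $m\in]0,\frac1{16}]$. From here to the end of Lemma~\ref{improve}, constants may also depend on $m$. A solution of $(E_r)$ in $\cC_1$ with $0\in\Gamma$ is called \emph{$\e$-flat} if there are a unit vector $\nu$ and Lipschitz functions $a^\pm(t)$, $b(t)$ such that, with $y=x\cdot\nu-b(t)$,
\begin{gather}
0\leqslant a^\pm\leqslant\tfrac18,\qquad a^++a^-\geqslant m,\label{F1}\\
r\leqslant\e^2,\qquad r|\dot a^\pm|\leqslant\e,\qquad|\dot b|\leqslant\tfrac14,\label{F2}\\
\chi=1\ \text{for }y>\e,\qquad\chi=0\ \text{for }y<-\e,\qquad|u_\pm-a^\pm y_\pm|\leqslant\e .\label{F3}
\end{gather}
We call $a^\pm$ the slopes and put $P(y,t)=a^+(t)y_+-a^-(t)y_-$. The profile is \emph{balanced} if $\dot b=a^--a^+$. Note that $|b(0)|\leqslant\e$. If $z\in\Gamma$ and $\cC_\ell(z)\subset\cC_1$, then $u_{z,\ell}$ is $\e/\ell$-flat with the same slopes.

\begin{lemma}\label{balance}
An $\e$-flat solution with $\e\leqslant\frac18$ is $N_0\e$-flat with a balanced profile, with the same $\nu$ and $a^\pm$.
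\end{lemma}

\begin{proof}
We have
$$
\partial_t\big(r\beta(u)+\chi-\one_{\{y>0\}}\big)-\Delta(u-P)=(\dot b+a^+-a^-)\,\delta(y).
$$
The functions under $\partial_t$ and $\Delta$ are bounded by $N\e$ in $L^1(B_1)$ at each time. Test with $\zeta(x-b(t)\nu)$, where $\zeta\in C_0^\infty(B_{1/2})$ has integral $1$ over $\nu^\perp$, and integrate from $0$ to $t$. This gives $|b(t)-b(0)-\int_0^t(a^--a^+)|\leqslant N\e$. So $b$ may be replaced by $b(0)+\int_0^t(a^--a^+)$.
\end{proof}

\begin{lemma}\label{harnack}
There are $\rho,\eta\in]0,\frac12]$ and $\e_1>0$ with the following property. If $u$ is $\e$-flat with a balanced profile and $\e\leqslant\e_1$, then (\ref{F3}) holds in $\cC_\rho$ with $(1-\eta)\e$ in place of $\e$ and $y-d$ in place of $y$, for some constant $d$.
\end{lemma}

\begin{proof}
Let $\nu=e_n$. Apply Lemma~\ref{bulk}, with $M=\sigma=1$, to $u_+$ with $Y=y$ and, after a reflection, to $u_-$ with $Y=-y$. We obtain slopes $\tilde a^\pm$ such that, for $|x'|,|y|\leqslant R$ and $|t|\leqslant\frac18$,
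$$
u\geqslant\Phi_0(y-\e,t),\qquad\Phi_0(Y,t):=\big(\tilde a^++\e(c_0a^+-N_1R^{3/4})\big)_+Y_+-\tilde a^-Y_- .
$$
Put $\mu=c_0m/8$ and $\Lambda=N_2R^{-1/4}$. The constant $N_2$ is specified below and does not depend on $R$. We choose $R$ so small that
$$
N_1R^{3/4}+2\Lambda R+3R\leqslant\mu,
$$
and $\e_1$ is chosen last.

\emph{The barrier.} Let $A^+=\tilde a^++\e(c_0a^+-\mu)$, $A^-=\tilde a^-+\e\mu$, and
$$
\Phi(Y,t)=\begin{cases}(A^+Y+\e\Lambda Y^2)_+,&0\leqslant Y\leqslant2R,\\ A^-Y+\e\Lambda Y^2,&-2R\leqslant Y\leqslant0.\end{cases}
$$
By the choice of $R$ we have $\Phi\leqslant\Phi_0$ and $Y\Phi\geqslant0$. In the sense of measures,
\begin{equation}\label{convex}
\Phi_{YY}\geqslant2\e\Lambda\one_{\{\Phi\ne0\}}+(A^+-A^-)\,\delta(Y).
\end{equation}
Set $q=\big[(\tilde a^+-a^+)-(\tilde a^--a^-)\big]/\e$, and define $h$ and $h^*$ by
$$
\dot h=q+c_0a^+-3\mu,\qquad\dot h^*=-q+c_0a^--3\mu,\qquad h(-T)=h^*(-T)=0 .
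$$
By (\ref{slope}), $|\dot h|,|\dot h^*|\leqslant N_3$ with $N_3\geqslant1$. We take $T=R^2/(8N_3)$, so that $|h|,|h^*|\leqslant R^2/4$ on $[-T,T]$. In $U=B_{R/2}\times]-T,T[$ consider
$$
Y=y-\e+\e\big(h(t)-|x|^2\big),\qquad\underline u=\Phi(Y,t),\qquad\underline\chi=\one_{\{Y>0\}}.
$$
In $U$ we have $|y|\leqslant R$, $|Y|\leqslant2R$, $\Delta Y=-2n\e$ and $\big||DY|^2-1\big|\leqslant3\e R$.

We claim that $(\underline u,\underline\chi)$ is a subsolution of $(E_r)$. We have $\Delta\underline u=\Phi_{YY}|DY|^2+\Phi_Y\Delta Y$. Also $|\Phi_Y|,|\partial_tY|\leqslant1$, $r\leqslant\e$, and $r|\dot A^\pm|\,|Y|\leqslant N\e R^{-1/4}$ by (\ref{slope}). Hence, almost everywhere,
$$
|\Phi_Y\Delta Y|+r|\partial_t\beta(\underline u)|\leqslant N_2\e R^{-1/4}\one_{\{\Phi\ne0\}},
$$
and this fixes $N_2$. These terms are absorbed by the first term of (\ref{convex}). It remains to compare the coefficients of $\delta(Y)$. Since the profile is balanced and $|A^+-A^-|\leqslant1$,
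$$
\partial_tY=a^+-a^-+\e\dot h=A^+-A^--\e\mu\leqslant(A^+-A^-)|DY|^2 .
$$
The claim follows.

\emph{Comparison.} On $\partial'U$ we have $Y\leqslant y-\e$. Since $\Phi_0$ is non-decreasing in $Y$, it follows that $\underline u\leqslant u$ and $\underline\chi\leqslant\chi$ there. Apply Fact~\ref{comp}, and then repeat the argument for $(-u,1-\chi)$, which interchanges the phases. We find that, in $U$,
$$
\chi=1\ \text{ for }y>\e(1-h+|x|^2),\qquad\chi=0\ \text{ for }y<-\e(1-h^*+|x|^2).
$$
The unknown function $q$ cancels in the sum $h+h^*$, so
$$
h(0)+h^*(0)\geqslant(c_0m-6\mu)T=2\mu T .
$$
Let $d=\e(h^*(0)-h(0))/2$ and $\eta=\mu T/2$. If $\rho\leqslant T$ is small, the first two conditions in (\ref{F3}) hold in $\cC_\rho$ as stated. Finally, $|d|\leqslant\e$, and (\ref{slope}), (\ref{trap}) give in $\cC_\rho$
$$
|u_\pm-a^\pm(y-d)_\pm|\leqslant\tfrac14\e+N\e(\rho+\e)\leqslant\tfrac12\e ,
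$$
provided that $\rho$ and $\e_1$ are small.
\end{proof}

\begin{lemma}\label{holder}
There is $\gamma>0$ such that the following holds for an $\e$-flat solution with a balanced profile. If $z\in\Gamma\cap\cC_{3/4}$ and $\bar z=(\bar x,\bar t)\in\cC_1$, then
\begin{align}
\big|u(\bar z)-P\big(y(\bar z)-y(z),\bar t\,\big)\big|&\leqslant N\e(|z-\bar z|+\e)^\gamma,\label{H1}\\
|y(\bar z)-y(z)|&\leqslant N\e(|z-\bar z|+\e)^\gamma\quad\text{if }\bar z\in\Gamma.\label{H2}
\end{align}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{harnack} successively to $u_{z,\ell_j}$, where $\ell_j=\rho^j/4$. After $j$ steps this function is $(1-\eta)^j\e/\ell_j$-flat, with the same slopes and a balanced profile. The process continues at least as long as $\ell_j\geqslant\e/\e_1$. For these $j$, (\ref{F3}) holds in $\cC_{\ell_j}(z)$ with $(1-\eta)^j\e$ and $y-d_j$. Since $z\in\Gamma$, we have $|y(z)-d_j|\leqslant(1-\eta)^j\e$. This gives both estimates, with $\rho^\gamma=1-\eta$.
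\end{proof}

\section{Improvement of flatness}
We begin with the linearized problem. In it $D$ and $\Delta$ act in the variables $(x',y)$.

\begin{lemma}\label{linear}
Let $a(t)$ be measurable with $m\leqslant a\leqslant1$, and let $g(x',t)$ be continuous with $|g|\leqslant1$. Let $W(x',y,t)$ be even in $y$, with $|W|\leqslant4$. Suppose that, for $|x'|,|y|,|t|<\frac12$,
\begin{equation}\label{lin}
\Delta W=-2\,\partial_tg\,\delta(y),\qquad|W+ag|\leqslant N|y|^\gamma .
\end{equation}
Then $|Dg|+|D^2g|+|\partial_tg|+|D\partial_tg|\leqslant N$ for $|x'|,|t|\leqslant\frac14$.
\end{lemma}

\begin{proof}
The problem is invariant under translations in $x'$, so we may mollify in $x'$. For almost every $t$ the function $W$ is then harmonic in $\{y>0\}$ and smooth up to $y=0$, where
$$
W=-ag,\qquad\partial_yW=-\partial_tg .
$$
Let $\zeta=\zeta_1(x',y)\zeta_2(t)$ be a cut-off function. Multiplying $\Delta W=0$ by $\zeta^2W/a$, we get
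$$
\int_{y=0}\zeta^2g\,\partial_tg+\frac1a\int_{y>0}DW\cdot D(\zeta^2W)=0 .
$$
Integrate this in $t$. The term containing $\dot\zeta_2$ is estimated by means of $m^2\zeta_1^2g^2\leqslant\int_0^{1/2}|\partial_y(\zeta_1^2W^2)|\,dy$. Young's inequality then gives
$$
\sup_t\int_{y=0}\zeta^2g^2+\iint_{y>0}\zeta^2|DW|^2\leqslant N(\zeta)\iint_{\operatorname{supp}\zeta}W^2 .
$$
The $x'$-derivatives of $(W,g)$ solve the same problem. By induction and Sobolev embedding, all $x'$-derivatives of $g$ are locally bounded, independently of the mollification. Boundary estimates for the harmonic function $W(\cdot,t)$ now bound $\partial_tg$ and $D\partial_tg$.
\end{proof}

\begin{lemma}\label{improve}
There are $\varrho\in]0,\frac1{64}]$ and $\e_2>0$ with the following property. If $u$ is $\e$-flat and $\e\leqslant\e_2$, then $u_{0,\varrho}$ satisfies (\ref{F2}) and (\ref{F3}) with $\varrho^{1/2}\e$ in place of $\e$, for some $\hat\nu$, $\hat b$ and $\hat a^\pm\geqslant0$ such that
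$$
|\hat\nu-\nu|+|\hat a^\pm(t)-a^\pm(\varrho t)|\leqslant N\e .
$$
\end{lemma}

\begin{proof}
Consider any sequence of solutions whose flatness parameters tend to zero. It suffices to prove the assertion for all large indices along a subsequence, with $\varrho$ and $N$ independent of the sequence. By Lemma~\ref{balance} the solutions are $\e_j$-flat with balanced profiles, where $\e_j$ is $N_0$ times the original parameter. We take $\nu=e_n$ and omit the index $j$ where possible.

\emph{Step 1: compactness.} Off $\Gamma$ the function $\chi$ is locally constant. So for $|x'|,|t|\leqslant\frac12$ the segment $\{|y|\leqslant\e_j\}$ over $(x',t)$ meets $\Gamma$. Choose a point of intersection, and denote its $y$-coordinate by $\e_jg_j(x',t)$. By (\ref{H2}), a subsequence of $g_j$ converges uniformly to a continuous function $g$ with $|g|\leqslant1$. Moreover, there are $\sigma_j\to0$ such that
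\begin{equation}\label{thin}
\chi=1\ \text{ for }y>\e_j(g+\sigma_j),\qquad\chi=0\ \text{ for }y<\e_j(g-\sigma_j).
\end{equation}

\emph{Step 2: the limit problem.} In the coordinates $(x',y,t)$, with $|x'|,|y|,|t|<\frac12$, put
$$
v_j=\frac{u-P}{\e_j},\qquad\xi_j=\frac{\chi-\one_{\{y>0\}}}{\e_j}.
$$
Since the profile is balanced,
\begin{equation}\label{weak}
(\partial_t-\dot b\,\partial_y)\Big(\xi_j+\frac r{\e_j}\beta(u)\Big)=\Delta v_j .
\end{equation}
We have $|v_j|\leqslant2$. Passing to a subsequence, we may assume that $v_j\to v$ and $a^++a^-\to a$ weakly$^*$ in $L^\infty$. Then $m\leqslant a\leqslant1$. The term $r\beta(u)/\e_j$ tends to zero uniformly, because $r\leqslant\e_j^2$. The function $\xi_j$ is supported in $|y|\leqslant\e_j$ and bounded by $1/\e_j$, and $\int\xi_j\,dy\to-g$ uniformly by (\ref{thin}).

Test (\ref{weak}) with a smooth function $\zeta$ which is even in $y$. Then $\partial_y\zeta=O(|y|)$, so the term with $\dot b$ disappears in the limit, and
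$$
\iint v\,\Delta\zeta=\iint_{y=0}g\,\partial_t\zeta .
$$
Hence $W(x',y,t)=v(x',y,t)+v(x',-y,t)$ satisfies the equation in (\ref{lin}). Next apply (\ref{H1}), taking for $z$ the chosen point of $\Gamma$ over $(x',t)$. For $\pm y>\e_j$ it gives
$$
|v_j+a^\pm g_j|\leqslant N(|y|+\e_j)^\gamma .
$$
Since $g_j\to g$ uniformly, the inequality in (\ref{lin}) follows. Thus Lemma~\ref{linear} applies to $g$.

\emph{Step 3: the new profile.} Put $f=b+\e_jg$ and $Y=x_n-f$. By (\ref{thin}) and Lemma~\ref{linear}, we may apply Lemma~\ref{bulk} to $u_+$ and, after a reflection, to $u_-$. Here $\sigma=\sigma_j$, $R=2\varrho$, and $M$ depends only on $n$, $c^\pm$ and $m$. For large $j$ we obtain slopes $\tilde a^\pm\geqslant0$ which satisfy (\ref{slope}) and
$$
|u_\pm-\tilde a^\pm Y_\pm|\leqslant N\varrho^{7/4}\e_j\quad\text{in }\cC_\varrho .
$$
Let $\hat\nu$ be the unit vector in the direction $(-\e_jDg(0,0),1)$, and let $\tilde b(t)=b(t)+\e_jg(0,t)$. By Lemma~\ref{linear}, for large $j$ we have $|\dot{\tilde b}|\leqslant\frac14$ and
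$$
|Y-(x\cdot\hat\nu-\tilde b(t))|\leqslant N\varrho^2\e_j\quad\text{in }\cC_\varrho .
$$
Set $\hat a^\pm(t)=\tilde a^\pm(\varrho t)$ and $\hat b(t)=\tilde b(\varrho t)/\varrho$. Then $u_{0,\varrho}$ satisfies (\ref{F3}) with parameter $N\varrho^{3/4}\e_j$, and $r\varrho\,|\dot{\hat a}^\pm|\leqslant N\varrho^{3/4}\e_j$. The constant $N$ depends neither on $\varrho$ nor on the sequence. We fix $\varrho$ so that $NN_0\varrho^{3/4}\leqslant\varrho^{1/2}$. The remaining condition $r\varrho\leqslant(\varrho^{1/2}\e)^2$, for the original parameter $\e$, follows from $r\leqslant\e^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Let $\nu=e_n$ and replace $u$ by $u_{0,r}$, which solves $(E_r)$.

We first find a scale at which the solution is flat in the sense of \S3. Apply Lemma~\ref{bulk} to $w=\e_0u_\pm$, with $\e=\e_0$, $a=0$, $\sigma=1$ and $M=K$, and divide by $\e_0$. We get functions $a^\pm(t)$ such that, for $|x'|,|y|\leqslant R$ and $|t|\leqslant\frac18$,
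$$
0\leqslant a^\pm\leqslant N_4,\qquad rR^2|\dot a^\pm|\leqslant N_4R^{3/4},\qquad|u_\pm-a^\pm y_\pm|\leqslant N_4(R^{7/4}+\e_0).
$$
Here $N_4=N_4(K)\geqslant K$ does not depend on $R$. At $y=R$, the hypothesis and (\ref{trap}) give $(R-\e_0)/K\leqslant a^+(R+\e_0)$. So $a^+\geqslant1/(2K)$ if $\e_0$ is small.

Put $\kappa=1/(16N_4)$, $m=\kappa/(4K)$ and $\ell=R/2$. The pair
$$
\kappa\ell^{-1}u(\ell x,\kappa\ell t),\qquad\chi(\ell x,\kappa\ell t)
$$
solves $(E_{r\ell/\kappa})$ in $\cC_1$, and we denote it by $(u,\chi)$ again. If $\e_0$ is small in terms of $R$, it is $\e$-flat with $\e=N(K)R^{3/4}$. Its slopes lie in $[0,\frac1{16}]$, and their sum is at least $2m$. Since $m$ does not depend on $R$, we can make $\e$ as small as we need by choosing first $R$ and then $\e_0$.

Let $z\in\Gamma\cap\cC_{1/2}$. We apply Lemma~\ref{improve} successively to $u_{z,\ell_j}$, where $\ell_j=\varrho^j/2$. The slopes change in total by at most $N\e\sum\varrho^{j/2}$, so (\ref{F1}) is preserved. The directions converge to a unit vector $\nu_z$ at the rate $N\e\ell_j^{1/2}$, and $|\nu_z-e_n|\leqslant N\e$. From (\ref{F2}) and (\ref{F3}) we conclude that
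$$
|(\bar x-x)\cdot\nu_z|\leqslant\tfrac14|\bar t-t|+N\e|\bar z-z|^{3/2}\qquad\text{for all }\bar z\in\Gamma\cap\cC_{1/2}(z).
$$
Every vertical segment over $\{|x'|,|t|<\frac18\}$ meets $\Gamma$. Hence, over this set, $\Gamma$ is the graph of a Lipschitz function $f$, and $\chi=\one_{\{x_n>f\}}$. Taking $\bar t=t$, we see that $f(\cdot,t)\in C^{1,1/2}$ uniformly in $t$. By interpolation, $Df$ is H\"older continuous in $t$ with exponent $\frac13$.

Thus the graph belongs to the parabolic H\"older class $H_{1+1/2}$. The functions $u_\pm$ solve heat equations on its two sides and vanish on it. By the boundary gradient estimate \cite[Chs.~IV, VI]{Li96}, $Du_\pm$ are H\"older continuous up to the graph, with exponent $\frac12$ in $x$ and $\frac14$ in $t$. Integration by parts in the equation gives (\ref{stefan}) almost everywhere. Its right-hand side belongs to $C^{1/4}$. Hence $f\in C^{1,1/4}$, and (\ref{stefan}) holds everywhere. It remains to scale back and to require $\e_0\leqslant\kappa\ell/8$.
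\end{proof}

\section{Regularity at almost every point}
Theorem~\ref{flat} needs linear bounds on a time interval of length $r$, which is much longer than the diffusion time $r^2$. The next lemma provides them.

\begin{lemma}\label{expand}
Let $f$ and $h$ be as in Fact~\ref{lip}. At $\cH^n$-almost every point $z^0$ of the graph, $f$ is differentiable and there is $\alpha\in]0,\infty[$ such that
$$
h(z^0+z)=\alpha\,l(z)_++o(|z|),\qquad l(z)=x_n-Df\cdot x'-t\,\partial_tf ,
$$
where the derivatives of $f$ are taken at $z^0$.
\end{lemma}

\begin{proof}
Let $z^0=0$ be a point of differentiability of $f$ which is also a Lebesgue point of $k$, with $0<k(0)<\infty$. Put $H(r)=h(re_n,0)$. For small $r$, the interior Harnack inequality and Fact~\ref{lip}(a) give
$$
H(2r)\leqslant Nh(re_n/2,r^2)\leqslant NH(r).
$$
By this and Fact~\ref{lip}(a), the functions $h_r(z)=h(rz)/H(r)$ are locally uniformly bounded. They are monotone along a fixed open cone of directions, so they are precompact in $L^1_{loc}$. They are at least $1$ on the translate of that cone by $e_n$. Hence every limit $h_0$ as $r\to0$ is non-zero. It vanishes in $\{l<0\}$. Further,
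$$
\Delta h_r-cr\,\partial_th_r=\frac r{H(r)}\,k(rx',rt)\,\delta\Big(x_n-\frac{f(rx',rt)}r\Big).
$$
Since $k(0)>0$, the ratio $r/H(r)$ is bounded. If it tends to $s$ along the subsequence, then $\Delta h_0=sk(0)\,\delta(l)$. Put $\alpha=k(0)/|Dl|^2$. For almost every $t$, the function $h_0-s\alpha l_+$ is harmonic in $\R^n$ and vanishes in a half-space. Therefore $h_0=s\alpha l_+$, and $s>0$.

It follows that $h(rz)/r\to\alpha l_+$ in $L^1_{loc}$ as $r\to0$. These functions are monotone along an open cone and the limit is continuous. So the convergence is locally uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}]
The cone points can be split into countably many sets $E$ of the following kind. After a rotation of $\R^n$, all points of $E$ admit the same cone $\mathcal K=\{x_n>L|(x',t)|\}$ in balls of the same radius $d_0$, and $\operatorname{diam}E<d_0/2$. Define
$$
f^+=\inf_{\bar z\in E}\big(\bar x_n+L|(x',t)-(\bar x',\bar t)|\big),\qquad f^-=\sup_{\bar z\in E}\big(\bar x_n-L|(x',t)-(\bar x',\bar t)|\big).
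$$
No point of $E$ lies in the cone of another one. Hence $f^\pm$ are Lipschitz, $f^-\leqslant f^+$, and $E$ lies on both graphs. Near $E$ we have $u>0$ for $x_n>f^+$ and $\chi=0$ for $x_n<f^-$.

Fix a point of $E$. Over a small cylinder in the variables $(x',t)$ around it, and with a small $d>0$, we solve three Dirichlet problems:
\begin{itemize}
\item $\Delta h_1=c^+\partial_th_1$ in $\{f^+<x_n<f^++d\}$, with data $u\,(x_n-f^+)/d$;
\item $\Delta h_2=c^+\partial_th_2$ in $\{f^-<x_n<f^-+d\}$, with data $u_++x_n-f^-$;
\item $\Delta h_3=c^-\partial_th_3$ in $\{f^+-d<x_n<f^+\}$, with data $u_-+f^+-x_n$.
\end{itemize}
Each $h_i$ is positive and vanishes continuously on the relevant graph; we extend it by zero across that graph. By Fact~\ref{sub} and the maximum principle, near the chosen point
$$
h_1\leqslant u_+\leqslant h_2,\qquad u_-\leqslant h_3 .
$$
At almost every nearby point $z^0\in E$, Lemma~\ref{expand} applies to all three functions (to $h_3$ after a reflection). Since $f^-\leqslant f^+$ with equality at $z^0$, the two graphs have the same tangent plane there. Move $z^0$ to the origin and write this plane as $y=x\cdot\nu-Vt=0$, with $\nu_n>0$. Then, for some $\alpha>0$,
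$$
|u|=O(|z|),\qquad u_+\geqslant\alpha y_+-o(|z|),\qquad\chi=0\ \text{ for }y<-o(|z|).
$$
Choose $K$ large in terms of $\alpha$, $V$ and the constant in the first relation. The hypotheses of Theorem~\ref{flat} then hold for all small $r$, so $z^0$ is regular. Countably many such neighbourhoods cover $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Theta$ be the function of Lemma~\ref{level}. Its values at points of local extremum form an at most countable set. For any other $\theta$, every neighbourhood of a point of $\{\Theta=\theta\}\cap Q$ contains points with $u>0$ and points with $u<0$. Hence
$$
\Gamma=\{u=0\}\cap Q=\{\Theta=\theta\}\cap Q .
$$
The coarea formula in $\R^{n+1}$ now gives (i).

Let $Z\subset Q$ be the set where $\Theta$ is not differentiable or $D\Theta=0$. By Rademacher's theorem and the coarea formula in $\R^n$,
$$
\int_\R\int_0^\infty\cH^{n-1}\big(\{x:(x,t)\in Z,\ \Theta(x,t)=\theta\}\big)\,dt\,d\theta=\iint_Z|D\Theta|\,dx\,dt=0 .
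$$
So, for almost every $\theta$, almost all time slices of $\Gamma\cap Z$ are $\cH^{n-1}$-null. Every point of $\Gamma\setminus Z$ is a cone point, with axis along $D\Theta$. By Theorem~\ref{cone}, $\cH^n(\Sigma\setminus Z)=0$. Hence almost all time slices of $\Sigma\setminus Z$ are $\cH^{n-1}$-null as well. This proves (ii).

The regular points form an open subset of $\Gamma$ by definition. Suppose that a cylinder $B\times I$ around a point of $\Gamma$ contains none of them. By (i) and (ii), for almost every $t\in I$ the zero set of $u(\cdot,t)$ in $B$ is $\cH^{n-1}$-null, so it does not disconnect $B$. By continuity, there is no $t\in I$ for which $u(\cdot,t)$ changes sign in $B$.

However, $u$ takes both signs in $B\times I$. Suppose, for definiteness, that $u(x,t_1)>0$ and that negative values occur at later times. Let $t_2$ be the infimum of these later times. Then $u\geqslant0$ in $B\times[t_1,t_2]$, and Fact~\ref{sub} gives $u(x,t_2)>0$. So for $t$ close to $t_2$ we have $u(x,t)>0$, and therefore $u(\cdot,t)\geqslant0$ in $B$. This contradicts the definition of $t_2$ and proves (iii).
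\end{proof}

\end{document}
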